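\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{alphth}{Theorem}
\renewcommand{\thealphth}{\Alph{alphth}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pin}{\mathrm{pin}}
\newcommand{\eps}{\varepsilon}

\title{A new finite $H$--space at the prime two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P45; Secondary 55P60, 55Q40, 55R10, 57T20}
\keywords{finite $H$--spaces, principal bundles, octonions, $2$--compact groups}

\begin{document}

\begin{abstract}
We prove that a certain principal $S^3$--bundle over $SU(4)$ is an
$H$--space. Its $2$--completion is indecomposable, and is not a product of
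Lie groups, seven--spheres and Dwyer--Wilkerson spaces. Thus the known list
of simply connected finite $H$--spaces at the prime $2$ is not complete. We
also decide which principal bundles over $S^7$ with simply connected compact
structure group are $H$--spaces at the prime $2$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Throughout, a finite $H$--space means an $H$--space with the homotopy type of
a connected finite complex, and two spaces are called $2$--equivalent if their
$2$--completions are homotopy equivalent.

At an odd prime there is a large supply of $H$--spaces with finite
cohomology. It includes all odd dimensional spheres by Adams \cite{adams},
and the spaces with torsion constructed by Harper \cite{harper}. At the prime
$2$ the supply is much smaller. To the best of our knowledge, every simply
connected example found so far is $2$--equivalent to a product of spaces from
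the list
\begin{equation}\label{eq:list}
\text{simply connected compact simple Lie groups},\qquad S^7,\qquad DI(4),
\end{equation}
where $DI(4)$ is the space discovered by Dwyer--Wilkerson \cite{dw} in 1993.
Whether this list is complete is a basic question in the classification of
finite $H$--spaces.

Two classification theorems point to a positive answer. By Andersen--Grodal
\cite[Theorem~1.1]{ag} and M{\o}ller \cite{moller}, a connected $2$--complete
loop space with finite mod~$2$ cohomology is the product of a $2$--completed
compact Lie group and copies of $DI(4)$. Without any associativity
assumption, the list accounts for all simply connected finite $H$--spaces of
rank two, by Zabrodsky \cite{zab3} and Mimura--Nishida--Toda \cite{mnt}.

The classical examples which are not Lie groups do not leave the list either.
Let $\omega$ be the generator of $\pi_6(S^3)\cong\Z/12$ which classifies
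$Sp(2)\to S^7$, and let $E_{k\omega}$ be the principal $S^3$--bundle over
$S^7$ with characteristic class $k\omega$. By Hilton--Roitberg \cite{hr},
Stasheff \cite{stasheff} and Zabrodsky \cite{zab3}, $E_{k\omega}$ is an
$H$--space exactly when $k\not\equiv2\bmod 4$, and it is then $2$--equivalent
to $Sp(2)$ or $S^3\times S^7$. In the same way, the $H$--spaces of
Curtis--Mislin \cite{cm} and Zabrodsky \cite{zab2} differ from products of Lie
groups and seven--spheres only at odd primes or in the way their localizations
fit together.

We answer the question in the negative, using one of the bundles which is
\emph{not} an $H$--space. Put $E=E_{6\omega}$, and let $p\colon E\to S^7$ and
$q\colon SU(4)\to SU(4)/SU(3)=S^7$ be the projections. Define
\begin{equation}\label{eq:X}
X=\{(g,e)\in SU(4)\times E\mid q(g)=p(e)\}.
\end{equation}
This is a closed $2$--connected manifold of dimension $18$, and the first
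projection $\pi\colon X\to SU(4)$ is a principal $S^3$--bundle.

\begin{alphth}\label{thmA}
The manifold $X$ is an $H$--space. More precisely, it has a continuous
multiplication $m$ with a two--sided unit such that
$\pi(m(x,y))=\pi(x)\pi(y)$ for all $x,y\in X$.
\end{alphth}

Since $6\omega$ has order two, $X$ is equivalent to $S^3\times SU(4)$ at every
odd prime. At the prime $2$ it has the cohomology of this Lie group, but a new
homotopy type:

\begin{alphth}\label{thmB}
The $H$--space $X$ has the following properties:

\textup{(1)} $H^*(X;\Z/2)\cong H^*(S^3\times SU(4);\Z/2)$ as Hopf algebras over
the Steenrod algebra.

\textup{(2)} The $2$--completion of $X$ is not homotopy equivalent to a product
of two non--contractible spaces.

\textup{(3)} $X$ is not $2$--equivalent to any product of spaces from
\eqref{eq:list}, nor to any loop space.
\end{alphth}

The space $X$ can also be regarded as a principal $SU(3)\times S^3$--bundle
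over $S^7$. Together with the results quoted above, it settles the case of an
arbitrary simply connected structure group at the prime $2$. Recall that for a
simply connected compact simple Lie group, the $2$--component of $\pi_6$ is
$\Z/4$ for $S^3$, $\Z/2$ for $SU(3)$, and zero otherwise (see Mimura
\cite{mimura2}).

\begin{alphth}\label{thmC}
Let $K$ be a simply connected compact Lie group with simple factors
$K_1,\dots,K_r$. Let $P$ be a principal $K$--bundle over $S^7$, and let
$\chi_i\in\pi_6(K_i)_{(2)}$ be the components of its characteristic class.
Then $P_{(2)}$ is an $H$--space if and only if at least one of the following
holds:

\textup{(1)} $\chi_i=0$ for all $i$.

\textup{(2)} Some $\chi_i$ has order four.

\textup{(3)} $\chi_i\ne0$ for some $i$ with $K_i\cong SU(3)$.
\end{alphth}

We do not know whether $X$ has a homotopy associative multiplication, or
whether an example of rank three exists.

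As in Stasheff \cite{stasheff}, Harrison--Stasheff \cite{hs} and Zabrodsky
\cite{zab2}, the multiplication is found by solving a lifting problem for an
induced bundle. The new point is a cancellation. The octonion product on $S^7$
does not lift to $E$, and the obstruction is an element of $\pi_{13}(S^3)$.
The linear action of $SU(4)$ on $S^7$ differs from the octonion product by a
family of rotations of $\mathbb{R}^6$. This family contributes a second
obstruction, and we prove that the sum of the two is zero.

In Section~\ref{sec2} we describe bundles over $W\times S^7$ by clutching maps,
and use them to compute the pullback of $E$ along the action of $SU(4)$ on
$S^7$ (Theorem~\ref{thm:action}). In Section~\ref{sec3} we prove one result on
$E$ (Proposition~\ref{prop:E}) and one on maps from $SU(3)$ to $S^3$
(Proposition~\ref{prop:degree}), and deduce the three theorems.

\section{Twisted clutching maps}\label{sec2}

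We begin by listing what we use from Toda
\cite[Chapters V--VII, X, XII, XIV]{toda}, in his notation for the generators.
Write $\pi_k^n=\pi_k(S^n)_{(2)}$, and $\pi_k^S$ for the $2$--local stable
stems. The groups are
\begin{align*}
&\pi_6^3=\Z/4\{\nu'\},\qquad \pi_9^3=\pi_{10}^3=0,\qquad
 \pi_{11}^3=\Z/2\{\eps_3\},\\
&\pi_{13}^3=\Z/4\{\eps'\}\oplus\Z/2\{\eta_3\mu_4\},\qquad
 \pi_{16}^3=\Z/2\{\nu'\eta_6\mu_7\},\qquad \pi_{18}^3=\Z/2\{\bar\eps_3\},\\
&\pi_8^4=\Z/2\{\nu_4\eta_7\}\oplus\Z/2\{(\Sigma\nu')\eta_7\},\qquad
 \pi_{10}^4=\Z/8\{\nu_4^2\},\\
&\pi_{12}^5\cong\Z/2,\qquad
 \pi_{15}^5=\Z/8\{\nu_5\sigma_8\}\oplus\Z/2\{\eta_5\mu_6\},\qquad
 \pi_{20}^5\cong(\Z/2)^2,\\
&\pi_{19}^5=\Z/2\{\nu_5\zeta_8\}\oplus\Z/2\{\nu_5\bar\nu_8\nu_{16}\},\qquad
 \pi_{21}^5=\Z/2\{\mu_5\sigma_{14}\}\oplus\Z/2\{\eta_5\bar\eps_6\},\\
&\pi_{14}^6=\Z/8\{\bar\nu_6\}\oplus\Z/2\{\eps_6\},\qquad
 \pi_{21}^6=\Z/4\{\rho'''\}\oplus\Z/2\{\bar\eps_6\},\\
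&\pi_{11}^7=0,\qquad
 \pi_{15}^7=\Z/2\{\sigma'\eta_{14}\}\oplus\Z/2\{\bar\nu_7\}\oplus\Z/2\{\eps_7\},\\
&\pi_4^S=\pi_5^S=0,\qquad \pi_8^S=\Z/2\{\bar\nu\}\oplus\Z/2\{\eps\},\qquad
 \pi_{15}^S=\Z/32\{\rho\}\oplus\Z/2\{\bar\eps\}.
\end{align*}
The stable classes $\nu^2$ and $\mu\sigma$ are nonzero, and $\eta\bar\eps=0$
stably. The unstable relations we need are
\begin{gather}
2\nu'=\eta_3^3,\qquad \Sigma^2\nu'=2\nu_5,\qquad \eta_5\nu_6=0,\qquad
[\iota_4,\iota_4]=\pm(2\nu_4-\Sigma\nu'),\label{eq:rel1}\\
\eta_6\sigma'=4\bar\nu_6,\qquad \Sigma^2\eps'=\pm2\nu_5\sigma_8,\qquad
\nu'\bar\nu_6=\eps_3\nu_{11}.\label{eq:rel2}
\end{gather}

Put $S=S^3_{(2)}$ and $B=(BS^3)_{(2)}$, and let $\iota\colon\Sigma S\to B$ be
adjoint to the equivalence $S\simeq\Omega B$. When we compute with maps into
$2$--local spaces, we localize finite complexes at $2$ without changing their
names. For a complex with a single top cell, $\pin$ denotes the pinch map onto
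that cell. Since $S$ is a loop space, the sets $[Z,S]$ are groups and
precomposition with any map is a homomorphism. If $Z$ is a suspension, this
group structure agrees with the one given by the suspension coordinate.

Put $a=6\omega=\eta_3^3\in\pi_6(S^3)$. At the prime $2$ we have
$\omega=\pm\nu'$ and $a=2\nu'$, and $E$ is classified by
\[
\alpha=\iota\circ\Sigma a\colon S^7\longrightarrow B.
\]
The Whitehead product of $\alpha$ and $\iota$ lies in
$\pi_{10}(B)\cong\pi_9^3=0$. Hence we can fix a map
\[
\psi\colon S^7\times\Sigma S\longrightarrow B
\qquad\text{with}\qquad \psi|_{S^7\vee\Sigma S}=\alpha\vee\iota .
\]
We use $\psi$ to describe bundles over $W\times\Sigma Z$ whose restriction to
$W$ is induced from $E$. Below, $\Map$ denotes the space of unbased maps.

\begin{lemma}\label{lem:clutch}
Let $W$ be a finite complex, $u\colon W\to S^7$ a map, and $Z$ a based finite
complex. Take $\alpha u$ as the base point of $\Map(W,B)$. Then the formula
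\[
\Phi_u(c)(t\wedge z)(w)=\psi(u(w),t\wedge c(w,z))
\]
defines a bijection $\Phi_u\colon[W_+\wedge Z,S]\to[\Sigma Z,\Map(W,B)]$ of
based homotopy sets. It is natural in $Z$ and under restriction to subcomplexes
of $W$.
\end{lemma}

\begin{proof}
Let $L\to S^7$ be the fibration whose fibre over $v$ is the space of loops in
$B$ at $\alpha(v)$. The adjoint of $\psi$ is a map $S^7\times S\to L$ over
$S^7$ which is a homotopy equivalence on the fibre over the base point. It is
therefore a fibre homotopy equivalence. Pulling back along $u$ and taking
sections, we get a homotopy equivalence $\Map(W,S)\to\Omega\Map(W,B)$ which
preserves base points. It induces $\Phi_u$.
\end{proof}

If $W$ is based and $n\ge2$, let $\pr\colon W_+\wedge S^n\to S^n$ and
$k\colon W_+\wedge S^n\to W\wedge S^n$ be the projections. The cofibration
$S^n\to W_+\wedge S^n\to W\wedge S^n$ is split by $\pr$. Thus every homotopy
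class of based maps from $W_+\wedge S^n$ to a space $Y$ has a unique
expression
\begin{equation}\label{eq:split}
b\circ\pr+d\circ k\qquad
\text{with $b\in\pi_n(Y)$ and $d\in[W\wedge S^n,Y]$.}
\end{equation}

Write $G=SU(4)$, acting linearly on $S^7$. We denote the base point of $S^7$
by $1$, so that $q(g)=g(1)$. The goal of this section is the following formula
for the action:

\begin{theorem}\label{thm:action}
The two maps $G\times S^7\to B$ given by
\[
(g,v)\longmapsto\alpha(g(v))\qquad\text{and}\qquad
(g,v)\longmapsto\psi(q(g),(\Sigma a)(v))
\]
are homotopic.
\end{theorem}

Its proof rests on three calculations with maps into $S^3$. In these three
lemmas all spaces are localized at $2$. Let $Q=S^3\cup_\omega e^7$ be the
$7$--skeleton of $Sp(2)$.

\begin{lemma}\label{lem:Q}
For every map $h\colon Q\wedge S^3\to S^3$, the composite
$h\circ(1\wedge\omega)\colon Q\wedge S^6\to S^3$ is null homotopic.
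\end{lemma}

\begin{proof}
For $n\ge2$ we have $Q\wedge S^n\simeq S^{n+3}\cup_{2\nu}e^{n+7}$. Since
$\pi_9^3=0$, we can write $h\circ(1\wedge\omega)=\delta\circ\pin$ with
$\delta\in\pi_{13}^3$. The homomorphism
$\Sigma^2\colon\pi_{13}^3\to\pi_{15}^5$ is injective by \eqref{eq:rel2}. So is
$\pin^*\colon\pi_{15}^5\to[Q\wedge S^8,S^5]$, whose kernel is
$\pi_{12}^5\circ2\nu_{12}=0$. It therefore suffices to show that the double
suspension of $h\circ(1\wedge\omega)$ vanishes. Because
$\Sigma^2\nu'=2\nu_5$ and $1\wedge\nu_5$ is a suspension, this double
suspension is
\begin{equation}\label{eq:double}
\pm\,\Sigma^2(2h)\circ(1\wedge\nu_5).
\end{equation}

Let $j\colon Q\wedge S^3\to S^6\cup_{\nu_6}e^{10}$ be a map of degree one on
the bottom cell and degree $\pm2$ on the top cell. As $\eta_5\nu_6=0$, the map
$\eta_5$ extends to $\hat\eta\colon S^6\cup_{\nu_6}e^{10}\to S^5$. Put
$\bar\eta=\hat\eta j$. Since $\pi_{10}^3=0$, a map $Q\wedge S^3\to S^3$ is
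determined by its restriction to the bottom cell. Hence $2h$ is either $0$ or
$\eta_3^2\bar\eta$, and we may assume the latter. Since $\pi_{11}^7=0$, there
is $\gamma\in\pi_{15}^7$ with
\[
\Sigma^2\bar\eta\circ(1\wedge\nu_5)=\gamma\circ\pin .
\]

We claim that $\gamma$ is stably trivial. The stable map $\hat\eta\wedge\nu$
vanishes on the bottom cell, so it equals $\gamma'\circ\pin$ for some
$\gamma'\in\pi_8^S$. Then $\bar\eta\wedge\nu=\pm2\gamma'\circ\pin=0$. Thus
$\gamma\circ\pin$ is stably trivial, and the claim follows from $\pi_5^S=0$.

Consequently $\gamma$ is $0$ or $\sigma'\eta_{14}$. By \eqref{eq:rel2} we have
$\eta_5^2\sigma'=\eta_5\circ4\bar\nu_6=0$. So \eqref{eq:double}, which is
$\eta_5^2\gamma\circ\pin$, vanishes.
\end{proof}

\begin{lemma}\label{lem:eta}
We have $\eta_3^3\circ\pi_{14}^6=0$ and $\eta_3^3\circ\pi_{21}^6=0$.
\end{lemma}

\begin{proof}
For any $\gamma\in\pi_k^6$ we have
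$\eta_3^3\gamma=2(\nu'\gamma)=\nu'\circ2\gamma$. This is zero for
$\gamma=\eps_6$ and $\gamma=\bar\eps_6$, which have order two. It is zero for
$\gamma=\bar\nu_6$ since $\nu'\bar\nu_6=\eps_3\nu_{11}$. This gives the first
assertion.

Let $\gamma\in\pi_{21}^6$. As $4\gamma=0$, the stable class of $\gamma$ is a
linear combination of $8\rho$ and $\bar\eps$. Hence $\eta_5\gamma$ is stably
trivial. Since $\mu\sigma\ne0$ and $\eta\bar\eps=0$ stably, $\eta_5\gamma$ is
$0$ or $\eta_5\bar\eps_6$. In the second case
$\eta_3^3\gamma=\eta_3^3\bar\eps_6=0$.
\end{proof}

\begin{lemma}\label{lem:C}
Let $C=(S^{14}\vee S^{16})\cup e^{18}$, where the top cell is attached by
$(2n\nu_{14},\eta_{16})$ for some integer $n$. If $x\in[C,S^3]$ and $2x$
vanishes on $S^{14}$, then $2x=0$.
\end{lemma}

\begin{proof}
Let $M=S^{14}\cup_2e^{15}$. By assumption $c=x|_{S^{14}}$ extends to
$\bar c\colon M\to S^3$. There is a map $j\colon C\to M$ which is the inclusion
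on $S^{14}$, is constant on $S^{16}$, and satisfies
$\pin\circ j=n\nu_{15}\circ\pin$. Twice the identity of $M$ is
$\eta_{14}\circ\pin$ followed by the inclusion of the bottom cell. Hence
\[
2(\bar cj)=c\circ\eta_{14}\circ n\nu_{15}\circ\pin=0 .
\]
The class $x-\bar cj$ vanishes on $S^{14}$, so it comes from a map
$y\colon S^{16}\cup_\eta e^{18}\to S^3$. We are reduced to proving $2y=0$.

Since $\pi_{16}^3$ has order two, $2y=l\bar\eps_3\circ\pin$ for some
$l\in\{0,1\}$. The generator of $\pi_{16}^3$ has double suspension
$2\nu_5\eta_8\mu_9=0$. Thus $\Sigma^2y$ factors through an element of
$\pi_{20}^5\cong(\Z/2)^2$, and $2\Sigma^2y=0$. It follows that
$l\bar\eps_5\in\pi_{19}^5\circ\eta_{19}$. This subgroup is stably trivial,
because both generators of $\pi_{19}^5$ are multiples of $\nu$ and $\eta\nu=0$
stably. As $\bar\eps$ is stably nonzero, we get $l=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
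We express the difference of the two maps as a class $D\in[G\wedge S^6,S]$,
and then show that $D$ vanishes on larger and larger parts of $G$.

\emph{Step 1: the class $D$.}
Regard the octonions $\mathbb{O}$ as the Hermitian space $\mathbb{C}^4$, with
complex structure given by right multiplication by an imaginary unit $i$. Then
$S^7$ is the set of unit octonions. For $g\in G$ define an orthogonal
transformation $\tau(g)$ of $\mathbb{O}$ by
\begin{equation}\label{eq:tau}
g(v)=q(g)\cdot\tau(g)(v)\qquad(v\in\mathbb{O}).
\end{equation}
Clearly $\tau(g)$ fixes $1$. It also fixes $i$, since $g(i)=g(1)\cdot i$ by
complex linearity. Let $V\cong\mathbb{R}^6$ be the orthogonal complement of
$\{1,i\}$. Stereographic projection from $1$ identifies $S^7$ with the
one--point compactification $S^1\wedge S^6$ of $\mathbb{R}i\oplus V$. In these
coordinates $\tau(g)(t\wedge z)=t\wedge\tau(g)z$.

Apply Lemma~\ref{lem:clutch} to the identity map of $S^7$. The element
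$v\mapsto(u\mapsto\alpha(u\cdot v))$ of $\pi_7(\Map(S^7,B))$ equals
$\Phi_{\mathrm{id}}(c)$ for some $c\colon S^7_+\wedge S^6\to S$. Restricting
to $u=1$ and using \eqref{eq:split}, we find
\begin{equation}\label{eq:theta}
c=a\circ\pr+\theta\circ k\qquad\text{with $\theta\in\pi_{13}^3$.}
\end{equation}
Let $f\in\pi_7(\Map(G,B))$ be the element $v\mapsto(g\mapsto\alpha(g(v)))$,
based at $\alpha q$. In a homotopy from $\alpha(u\cdot v)$ to
$\Phi_{\mathrm{id}}(c)(v)(u)$, substitute $(q(g),\tau(g)v)$ for $(u,v)$. By
\eqref{eq:tau} this gives $f=\Phi_q(c\circ T)$, where
\[
T\colon G_+\wedge S^6\to S^7_+\wedge S^6,\qquad T(g,z)=(q(g),\tau(g)z).
\]
Since $\tau(1)$ is the identity, $\pr\circ T=\pr+J\circ k$ for some
$J\colon G\wedge S^6\to S^6$. Moreover $k\circ T=R\circ k$, where
\[
R\colon G\wedge S^6\to S^{13},\qquad R(g\wedge z)=q(g)\wedge\tau(g)z .
\]
Therefore
\begin{equation}\label{eq:D}
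f=\Phi_q(a\circ\pr+D\circ k),\qquad\text{where}\qquad
D=a\circ J+\theta\circ R .
\end{equation}
The second map in the theorem is adjoint to $\Phi_q(a\circ\pr)$. So it suffices
to prove $D=0$. For $W\subset G$ we write $D|_W$ for the restriction of $D$ to
$W\wedge S^6$.

\emph{Step 2: $D|_Q=0$.}
Consider $Q\subset Sp(2)\subset G$. The map $q|_Q$ is the pinch map, so
$\Sigma\omega\circ q|_Q$ is null homotopic, and hence so is $\alpha q|_Q$. As
$Sp(2)=Q\cup e^{10}$ and $\pi_{10}(B)=0$, the map $\alpha q$ is null homotopic
on all of $Sp(2)$. Let $f_Q\in\pi_7(\Map(Q,B))$ be the restriction of $f$. The
composite $f_Q\circ q|_Q$ is adjoint to
\[
Q\times Q\to B,\qquad(g,g')\longmapsto\alpha q(gg').
\]
Since $gg'\in Sp(2)$, it is freely null homotopic, and so it is null homotopic
as a based map. The cofibration
$Q\to S^7\xrightarrow{\Sigma\omega}S^4$ now gives
$f_Q=\beta\circ\Sigma\omega$ for some $\beta\in\pi_4(\Map(Q,B))$.

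By Lemma~\ref{lem:clutch} and \eqref{eq:split},
$\beta=\Phi_q(b\circ\pr+h\circ k)$ with $b\in\pi_3(S)$ and
$h\colon Q\wedge S^3\to S$. Naturality and injectivity of $\Phi_q$ yield
\[
a\circ\pr+D|_Q\circ k=b\omega\circ\pr+h\circ(1\wedge\omega)\circ k .
\]
Thus $D|_Q=h\circ(1\wedge\omega)$, which is zero by Lemma~\ref{lem:Q}.

\emph{Step 3: $\theta$ and $D$ are divisible by two.}
Since $\pi_9^3=\pi_{10}^3=0$, the homomorphism
$\pin^*\colon\pi_{13}^3\to[Q\wedge S^6,S]$ is bijective. The restriction of
$R$ to $Q\wedge S^6$ has degree $\pm1$ on the top cell, since $q|_Q$ does and
$(g,z)\mapsto(g,\tau(g)z)$ is a homeomorphism. By Step~2,
\[
\pm\,\theta\circ\pin=-a\circ J|_Q=-2(\nu'\circ J|_Q).
\]
Hence $\theta=2\theta'$ for some $\theta'\in\pi_{13}^3$, and
\begin{equation}\label{eq:even}
D=2D'\qquad\text{with}\qquad D'=\nu'\circ J+\theta'\circ R .
\end{equation}

\emph{Step 4: $D$ vanishes on the $7$--skeleton.}
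The standard cell structure of $G$ has one cell in each of the dimensions
$0,3,5,7,8,10,12,15$. Its $7$--skeleton is $A=\Sigma\mathbb{C}P^3$, and its
$5$--skeleton is $A'=\Sigma\mathbb{C}P^2$. Deform the inclusion of $Q$ into
$A$. It induces isomorphisms on $H_3$ and $H_7$, so its cofibre is $S^5$. By
Step~2, $D|_A$ is induced from some $e\in\pi_{11}^3$ through the map
$A\to S^5$. Then $D|_{A'}=\pm e\circ\pin$. But
$\pin^*\colon\pi_{11}^3\to[A'\wedge S^6,S]$ is an isomorphism of groups of
order two, and $D|_{A'}$ is divisible by two. Hence $e=0$ and $D|_A=0$.

\emph{Step 5: the top cells of $SU(3)\wedge S^6$ and $G\wedge S^6$ are
spherical.}
We embed the groups as orbits in representations (compare Rees \cite{rees}).
The group $SU(3)$ acts freely on the orbit of a pair of complex linearly
independent vectors in $\mathbb{C}^3\oplus\mathbb{C}^3=\mathbb{R}^{12}$. The
representation $\mathbb{R}^6$ of $G\cong Spin(6)$ restricts on $SU(3)$ to
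$\mathbb{C}^3$, and $SU(3)$ is the stabilizer of a vector in $\mathbb{C}^4$.
So $G$ has a free orbit in
$\mathbb{C}^4\oplus\mathbb{R}^6\oplus\mathbb{R}^6=\mathbb{R}^{20}$. These two
orbits have codimension $4$ and $5$, and a free orbit has trivial normal
bundle. After suspension, the Pontryagin--Thom construction gives maps
\[
s_1\colon S^{14}\to SU(3)\wedge S^6,\qquad s_2\colon S^{21}\to G\wedge S^6
\]
of degree $\pm1$ on the top cells.

\emph{Step 6: $D$ vanishes on the $12$--skeleton $G'$.}
Put $C=(G'/A)\wedge S^6$. In $H^*(G;\Z/2)=\Lambda(x_3,x_5,x_7)$ we have
$Sq^2x_3=x_5$, and all other Steenrod squares of positive degree vanish on the
generators. Thus
\[
Sq^2(x_3x_5)=0,\qquad Sq^4(x_3x_5)=0,\qquad Sq^2(x_3x_7)=x_5x_7,
\]
and so $C$ has the form required in Lemma~\ref{lem:C}.

By Miller \cite{miller}, the inclusion $A\subset G$ has a stable left homotopy
inverse. Hence so does $A/S^3\subset G'/S^3$. The complex
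$(G'/S^3)\wedge S^6$ has dimension $18$ and $(A/S^3)\wedge S^6$ is
$10$--connected. By the Freudenthal theorem, the second is therefore a homotopy
retract of the first. Since $\pi_9^3=\pi_{10}^3=0$, collapsing
$S^3\wedge S^6$ does not change the groups of maps to $S$. We obtain a split
exact sequence of abelian groups
\[
0\longrightarrow[C,S]\longrightarrow[G'\wedge S^6,S]\longrightarrow
[A\wedge S^6,S]\longrightarrow0 .
\]
By \eqref{eq:even}, Step~4 and the splitting, $D|_{G'}$ is the image of $2x$
for some $x\in[C,S]$.

The composite of $s_1$ with $SU(3)\wedge S^6\to C$ is the inclusion of
$S^{14}$ up to sign. The map $R$ is constant on $SU(3)\wedge S^6$, because $q$
is constant on $SU(3)$. Hence
\[
\pm2x|_{S^{14}}=D\circ s_1=a\circ Js_1\in\eta_3^3\circ\pi_{14}^6=0
\]
by Lemma~\ref{lem:eta}. Lemma~\ref{lem:C} now gives $2x=0$, so $D|_{G'}=0$.

\emph{Step 7: the top cell.}
By Step~5, the inclusion and $s_2$ give a homotopy equivalence
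$(G'\wedge S^6)\vee S^{21}\to G\wedge S^6$. On the sphere,
\[
D\circ s_2=a\circ Js_2+\theta'\circ2(Rs_2).
\]
The first term lies in $\eta_3^3\circ\pi_{21}^6$, which is zero by
Lemma~\ref{lem:eta}. The second is zero because $Rs_2$ lies in
$\pi_{21}(S^{13})\cong\pi_8^S$, a group of exponent two. Together with Step~6,
this proves $D=0$ and hence the theorem.
\end{proof}

\section{Proofs of Theorems A, B and C}\label{sec3}

Theorem~\ref{thm:action} expresses the action of $G$ in terms of $\psi$. The
next result says that $\psi$ no longer depends on its second variable once that
variable is lifted to $E$.

\begin{prop}\label{prop:E}
The map $S^7\times E\to B$ given by
$(u,e)\mapsto\psi(u,(\Sigma a)(p(e)))$ is homotopic to
$(u,e)\mapsto\alpha(u)$.
\end{prop}

\begin{proof}
We have $E\simeq S^3\cup_ae^7\cup e^{10}$, and $p$ restricts to the pinch map
on the $7$--skeleton. So $\Sigma a\circ p$ is null homotopic on this skeleton,
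and $\Sigma a\circ p\simeq\gamma\circ\pin$ for some $\gamma\in\pi_{10}(S^4)$.

As a principal bundle over $S^7$, the manifold $E$ is parallelizable. Hence
there is a stable map $s\colon S^{10}\to E$ of degree one, and stably
\[
\gamma=\eta^3\circ ps\in\eta^3\cdot\pi_3^S=0 .
\]
The generator $\nu_4^2$ of $\pi_{10}^4$ is stably nonzero. Thus $\gamma$ is
divisible by two.

Let $\beta\colon S^4\to\Map(S^7,B)$ be the adjoint of $\psi$, based at
$\alpha$. By Lemma~\ref{lem:clutch}, the group $\pi_{10}(\Map(S^7,B))$ is in
bijection with $[S^7_+\wedge S^9,S]\cong\pi_9^3\oplus\pi_{16}^3$, so it has
order two. Therefore $\beta\gamma=0$, and $\beta\circ\Sigma a\circ p$ is
homotopic to the constant map at $\alpha$. This is the assertion.
\end{proof}

To distinguish $X$ from $S^3\times SU(4)$ we use the following fact. It is a
consequence of the known attaching map of the top cell of $\Sigma SU(3)$ (see
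Mimura \cite{mimura1}), and we include a direct proof. Here $\Z_2$ denotes the
$2$--adic integers.

\begin{prop}\label{prop:degree}
The restriction to $S^3$ of any map $SU(3)\to(S^3)^\wedge_2$ has degree in
$4\Z_2$.
\end{prop}

\begin{proof}
Let $H\colon S^7\to S^4$ be the Hopf construction on the multiplication of
$S^3$. The Hopf construction on the multiplication
$SU(3)\times S^3\to SU(3)$ is a map $\Sigma^4SU(3)\to\Sigma SU(3)$ extending
$H$. Since $\pi_4(SU(3))=0$, the class $\eta_7$ dies in $\Sigma^4SU(3)$. Hence
$H\eta_7$ dies in $\Sigma SU(3)$.

Suppose that there is a map of degree $b\notin4\Z_2$. Composing it with a
self--map of $(S^3)^\wedge_2$ of degree $2/b$, we may assume $b=2$. Suspending
this map shows that $(2\iota_4)\circ H\eta_7=0$ in $\pi_8^4$. On the other
hand, $(2\iota_4)\circ H=2H\pm[\iota_4,\iota_4]$, since $H$ has Hopf invariant
$\pm1$. By \eqref{eq:rel1},
\[
(2\iota_4)\circ H\eta_7=[\iota_4,\iota_4]\eta_7=(\Sigma\nu')\eta_7\ne0,
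\]
a contradiction.
\end{proof}

We can now construct the multiplication.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\xi$ be the pullback of the bundle $\pi\colon X\to G$ along
\[
X\times X\to G,\qquad(x,y)\longmapsto\pi(x)\pi(y).
\]
We claim that $\xi$ is trivial. Write $x=(g,e)$ and $y=(g',e')$ as in
\eqref{eq:X}. At the prime $2$, the classifying map of $\xi$ sends $(x,y)$ to
$\alpha(q(gg'))=\alpha(g(p(e')))$. By Theorem~\ref{thm:action} and
Proposition~\ref{prop:E}, there are homotopies of maps $X\times X\to B$
\[
\alpha(g(p(e')))\simeq\psi(q(g),(\Sigma a)(p(e')))\simeq\alpha(q(g))
=\alpha(p(e)).
\]
The last map is null homotopic, because the pullback of a principal bundle to
its own total space is trivial. At an odd prime, the classifying map of $E$ is
already null homotopic. A map from a finite complex to a simply connected space
of finite type is null homotopic if it is so after localization at every prime
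(Hilton--Mislin--Roitberg \cite[Chapter~II, Section~5]{hmr}). The claim
follows.

A section of $\xi$ is a map $\phi\colon X\times X\to X$ with
$\pi\phi(x,y)=\pi(x)\pi(y)$. Choose a point $*\in\pi^{-1}(1)$. Using the right
action of $S^3$ on $X$, define continuous maps $d_1,d_2\colon X\to S^3$ by
\[
\phi(x,*)=x\,d_1(x),\qquad\phi(*,y)=y\,d_2(y).
\]
Then $d_1(*)=d_2(*)$, and we call this element $d$. Put
\[
m(x,y)=\phi(x,y)\,d_2(y)^{-1}\,d\;d_1(x)^{-1}.
\]
We have $m(x,*)=x$, $m(*,y)=y$ and $\pi m(x,y)=\pi(x)\pi(y)$, as required.
\end{proof}

\begin{remark}
If the element $\theta$ in \eqref{eq:theta} were zero, the same argument would
lift the octonion product to a multiplication on $E$. This is impossible by
Zabrodsky \cite{zab3}. As $\theta$ is divisible by two, we conclude that
$\theta=2\eps'$. So both terms of $D$ in \eqref{eq:D} are nonzero, already on
$Q$, although their sum vanishes.
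\end{remark}

We turn to the homotopy type of $X$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Since $H^4(G;\Z)=0$, the Gysin sequence of $\pi$ gives
\[
H^*(X;\Z)=\Lambda(y_3,x_3,x_5,x_7),
\]
where the $x_i$ come from $G$. Reduce mod $2$. After adding $x_3$ to $y_3$ if
necessary, we have $Sq^2y_3=0$, and then all Steenrod squares of positive
degree vanish on $y_3$. This class is primitive for dimensional reasons, and
$\pi^*$ is a map of Hopf algebras by Theorem~\ref{thmA}. This proves (1).

For (2), regard $X$ as a principal $SU(3)\times S^3$--bundle over $S^7$. Since
$Sp(2)\subset G$ acts transitively on $S^7$, its characteristic class is
$(j\omega,a)$, where $j\colon S^3\to SU(3)$ is the inclusion. The class
$j\omega$ generates $\pi_6(SU(3))\cong\Z/6$, because $\pi_6(G)=0$. Hence
\begin{equation}\label{eq:pi6}
\pi_6(X)_{(2)}\cong(\Z/2\oplus\Z/4)/\langle(1,2)\rangle\cong\Z/4 .
\end{equation}

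Suppose that $X^\wedge_2\simeq Y\times Z$ with neither factor contractible.
The mod~$2$ cohomology rings of $Y$ and $Z$ are exterior algebras, and the
degrees of their generators together form the sequence $(3,3,5,7)$. Say that
the generator of degree $5$ belongs to $Y$. Since $Sq^2$ is nonzero on
$H^3(X;\Z/2)$, it is nonzero on $H^3(Y;\Z/2)$. So the generators of $Z$ have
degrees $(3)$, $(7)$ or $(3,7)$. We exclude these cases in turn.

In the first case $Z\simeq(S^3)^\wedge_2$, and we get a map
$r\colon X\to(S^3)^\wedge_2$ which is surjective on $\pi_3$. Let
$b_1,b_2\in\Z_2$ be its degrees on the generators of $\pi_3(X)\cong\Z^2$ coming
from the factors $SU(3)$ and $S^3$ of the fibre. As $(j\omega,a)$ dies in $X$,
we have $b_1\omega+b_2a=0$ in $\pi_6^3$. By Proposition~\ref{prop:degree},
$b_1$ is divisible by four. Thus $b_2a=0$, and $b_2$ is even. This contradicts
the surjectivity of $r_*$.

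In the second case $Z\simeq(S^7)^\wedge_2$. The projection $X\to S^7$ is an
isomorphism on $H_7(-;\Z/2)$, so it has a homotopy section after
$2$--completion. This is impossible, since $(j\omega,a)$ is nonzero at the
prime $2$.

In the third case $H^*(Y;\Z/2)=\Lambda(u,Sq^2u)$ with $\deg u=3$. Then there is
a $7$--connected map $(S^3\cup_\eta e^5)^\wedge_2\to Y$, and so
$\pi_6(Y)\cong\pi_6(SU(3))_{(2)}\cong\Z/2$. This group is not a direct summand
of \eqref{eq:pi6}. Hence (2) holds.

If $X$ were $2$--equivalent to a product of spaces from \eqref{eq:list}, then
by (2) the product would have a single factor. But $\pi_3$ of each space in
\eqref{eq:list} has rank at most one, while $\pi_3(X)$ has rank two. Finally,
if $X$ were $2$--equivalent to a loop space, then $X^\wedge_2$ would be a
simply connected $2$--compact group. By \cite[Theorem~1.1]{ag}, it would be the
product of a $2$--completed compact connected Lie group and copies of $DI(4)$.
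The fundamental group of that Lie group would be finite of odd order, so we
could replace the group by its universal cover. We have just excluded such a
product, and (3) follows.
\end{proof}

The remaining theorem reduces to the bundles already considered. The reduction
uses fibre products of bundles in the manner of Hilton--Roitberg \cite{hr}.

\begin{proof}[Proof of Theorem~\ref{thmC}]
We localize all spaces at $2$, and regard $\chi_i$ as a map $S^7\to BK_i$. For
$I\subset\{1,\dots,r\}$, let $P_I$ be the homotopy fibre of
$(\chi_i)_{i\in I}\colon S^7\to\prod_{i\in I}BK_i$. If the composite
$P_I\to S^7\to BK_l$ is null homotopic for every $l\notin I$, then
\begin{equation}\label{eq:product}
P\simeq P_I\times\prod_{l\notin I}K_l .
\end{equation}
In that case $P$ is an $H$--space if and only if $P_I$ is, since a retract of
an $H$--space is an $H$--space.

Suppose first that some $\chi_i$ has order four, and take $I=\{i\}$. Then
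$P_I\simeq Sp(2)=Q\cup e^{10}$, and $P_I\to S^7$ restricts on $Q$ to the pinch
map up to sign. If $\chi_l\ne0$, then $K_l$ is $S^3$ or $SU(3)$. For both
groups $\omega^*\colon\pi_3(K_l)\to\pi_6(K_l)$ is surjective, so the composite
$P_I\to BK_l$ is null homotopic on $Q$. For both groups $\pi_9(K_l)$ is zero at
the prime $2$ (see \cite{mimura2}), so the composite is null homotopic on
$P_I$. By \eqref{eq:product}, $P$ is an $H$--space.

Suppose next that $2\chi_i=0$ for all $i$. Let $I$ contain one index $i$ with
$K_i\cong S^3$ and $\chi_i\ne0$, if there is such an index, and likewise one
with $K_i\cong SU(3)$ and $\chi_i\ne0$. Each of $\pi_6(S^3)$ and
$\pi_6(SU(3))$ has a unique element of order two. So every $\chi_l$ is either
zero or a copy of some $\chi_i$ with $i\in I$, and \eqref{eq:product} holds.

If condition (1) holds, then $P_I\simeq S^7$. If condition (3) holds, then
$P_I$ is $SU(4)$ or $X$, and the latter is an $H$--space by
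Theorem~\ref{thmA}. If neither holds, then $P_I\simeq E_{(2)}$. At odd primes
$E$ is equivalent to $S^3\times S^7$, whose rationalization has a unique
multiplication up to homotopy. By mixing of homotopy types \cite{zab1}, a
multiplication on $E_{(2)}$ would therefore give one on $E$, contrary to
\cite{zab3}. Hence $P$ is not an $H$--space in this last case, and the theorem
is proved.
\end{proof}

\end{document}
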